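\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Waf}{W_{\mathrm{af}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Toric degenerations of quasimap spaces]
{Quasimaps, toric degenerations, and quantum cohomology
for all flag varieties}
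\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/P$ be a flag variety of any Lie type. We prove that the
Drinfel'd compactification of the space of maps of any given degree
from the projective line to $G/P$ degenerates to an irreducible normal
toric variety, as does each of its Schubert and Richardson
subvarieties. More precisely, their coordinate rings have finite
Khovanskii bases with saturated value semigroups. These rings are
therefore Cohen--Macaulay with rational singularities, and the numbers
of rational curves satisfying two Schubert conditions and a collection
of hyperplane conditions at prescribed points are volumes of convex
polytopes. The method also gives toric degenerations of the conical
Coulomb branches of quivers without loops.
\end{abstract}

\maketitle

\section{Introduction}

A rational curve in a flag variety $G/P$ is given by a list of
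polynomials satisfying the Pl\"ucker relations. Allowing these
polynomials to have common zeros produces a projective variety
$\Q_d(G/P)$, the \emph{Drinfel'd compactification} or space of
\emph{quasimaps} of degree $d$. These spaces are finite-dimensional
models of the semi-infinite flag variety. Their degrees are
Gromov--Witten invariants, and their Hilbert functions govern quantum
$K$-theory~\cite{Bra,BF,FM}.

For the Grassmannian, Sottile and Sturmfels~\cite{SS} found a
\textsc{sagbi} basis that degenerates $\Q_d(G/P)$ and its Schubert
varieties to toric varieties. This reduces their degrees, Hilbert
functions and basic homological properties to convex geometry. Other
degenerations for the Grassmannian are given in~\cite{FMP}.
Ruffo~\cite{Ru} obtained a straightening law for the Lagrangian
Grassmannian and proposed the study of general flag varieties. Both
\cite{SS} and \cite{Ru} rest on computations with maximal minors.

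A good deal is now known in general type. Braverman and
Finkelberg~\cite{BF} proved that $\Q_d(G/B)$ is normal. Kato, Naito
and Sagaki~\cite{KNS} developed a standard monomial theory for
semi-infinite paths. Kato~\cite{Ka,Ka2} proved that Richardson
varieties of quasimaps are normal and that Schubert varieties of
quasimaps have rational singularities. To our knowledge, however, a
toric degeneration valid in all types has been available only for
$d=0$, where it is Caldero's theorem~\cite{Ca} on Schubert varieties.
The degenerations of Richardson varieties in~\cite{MG,Fu}, also for
$d=0$, are unions of toric varieties.

We construct a toric degeneration for every group, every parabolic
subgroup and every degree. A \emph{Richardson subvariety} of
$\Q_d(G/P)$ is the closure of the set of maps whose values at $0$ and
$\infty$ lie in two given opposite Schubert varieties. The space
$\Q_d(G/P)$ and its Schubert subvarieties are special cases. Let $I_P$
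index the fundamental weights that are characters of $P$. The following
is proved in Section~\ref{toric.sec}.

\begin{thm}\label{main.thm}
Let $Y$ be a Richardson subvariety of $\Q_d(G/P)$. The coordinate ring
\[
 \C[Y]:=\bigoplus_{\lambda\in\N^{I_P}}H^0(Y,\cO(\lambda))
\]
has a valuation whose value semigroup $\Gamma$ is the set of all
lattice points of a rational polyhedral cone in $\R^{I_P}\times\R^n$,
for some $n$, and $\C[Y]$ degenerates flatly, as a graded algebra, to
$\C[\Gamma]$. In particular $Y$, with any of its polarizations
$\cO(\lambda)$, degenerates to an irreducible normal toric variety.
\end{thm}

It follows that $\C[Y]$ is Cohen--Macaulay with rational singularities.
Its Hilbert function counts lattice points in convex polytopes, and the
volumes of these polytopes are intersection numbers in the quantum
cohomology of $G/P$ (Corollary~\ref{main.cor}). The proof also applies
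to Coulomb branches of quiver gauge theories
(Theorem~\ref{coulomb.thm}).

The argument uses neither equations for $Y$ nor canonical bases. We
find an open set $U$ whose complement is an anticanonical divisor, and
a term order for which \emph{every} Laurent monomial is the initial
term of a regular function on $U$. The Cartier operator then forces the
value semigroup to be saturated and finitely generated.

Section~\ref{prelim.sec} describes Richardson varieties of quasimaps
and their boundaries. Section~\ref{val.sec} contains the finite
generation criterion, and Section~\ref{gw.sec} relates degrees to
quantum cohomology. In Section~\ref{toric.sec} we verify the criterion
and derive the consequences.

\section{Preliminaries}\label{prelim.sec}

\subsection{Spaces of quasimaps}
Let $G$ be a simple, simply connected complex algebraic group. Fix
opposite Borel subgroups $B,B^-$ with unipotent radicals $N,N^-$. Let
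$T=B\cap B^-$, and let $W$ be the Weyl group, with longest element
$w_0$. The simple roots $\alpha_i$ and fundamental weights $\varpi_i$
are indexed by $I$. Let $V_i$ be the fundamental representation with
highest weight vector $\xi_i$ of weight $\varpi_i$. We write elements
of the coroot lattice as $\beta=\sum\beta_i\alpha_i^\vee$, identify
this lattice with $\Z^I$, and put $|\beta|=\sum\beta_i$.

Let $P\supseteq B$ be parabolic and let $d\in\N^{I_P}$. The space
$\M_d(G/P)$ of maps $\P^1\to G/P$ of degree $d$ is smooth and
irreducible~\cite{KP}. Such a map is a tuple $f=(f_i)_{i\in I_P}$ of
polynomials $f_i\in V_i[z]$, each taken up to a scalar. By definition,
$\Q_d(G/P)$ is the closure of $\M_d(G/P)$ in
$\prod_{i\in I_P}\P(V_i[z]_{\le d_i})$. For
$\lambda=\sum\lambda_i\varpi_i$, let $\cO(\lambda)$ be the line bundle
of multidegree $(\lambda_i)$. A point $c\in\P^1$ is a \emph{base point}
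of $f$ if some $f_i(c)$ is zero, where $f_i(\infty)$ means the
coefficient of $z^{d_i}$.

For $u,u'\in W$, put $X^u=\overline{B^-uP/P}$ and
$X_{u'}=\overline{Bu'P/P}$. The Richardson subvarieties are the
nonempty sets of the form
\[
 Y_d(u,u'):=\overline{\{f\in\M_d(G/P)\mid
 f(0)\in X^u,\ f(\infty)\in X_{u'}\}} .
\]

\subsection{The complete flag variety}
Let $\Waf=W\ltimes\Z^I$ be the affine Weyl group. For $x=ut_a\in\Waf$,
call $u$ the \emph{finite part} of $x$ and put $\ell(x)=\ell(u)+2|a|$.
If $\gamma$ is sufficiently deep in the dominant chamber, then
$xt_\gamma$ has Coxeter length $\ell(x)+2|\gamma|$, and the Bruhat
comparison of $xt_\gamma$ and $yt_\gamma$ is independent of $\gamma$.
This comparison defines the \emph{semi-infinite order} $x\le y$. It is
graded by $\ell$ and invariant under right multiplication by
translations~\cite{Lu}.

Let $\Q$ be the set of tuples $f=(f_i)_{i\in I}$ of nonzero Laurent
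polynomials $f_i\in V_i[z,z^{-1}]$, each up to a scalar, which
represent a point of $G/B$ for general $z$. Such a tuple determines a
map $\bar f:\P^1\to G/B$. Suppose that $\bar f(0)\in B^-uB/B$ and
$\bar f(\infty)\in Bu'B/B$, and that the lowest and highest exponents
in $f_i$ are $a_i$ and $b_i$. We then set $\pos_0f=ut_a$ and
$\pos_\infty f=u't_b$. Define
\begin{align*}
 X(v,w)&:=\{f\in\Q\mid v\le\pos_0f,\ \pos_\infty f\le w\},\\
 U(v,w)&:=\{f\in\Q\mid v=\pos_0f,\ \pos_\infty f=w,\
          \text{no base point in }\C^*\}.
\end{align*}
Multiplying each $f_i$ by $z^{a_i}$ replaces $(v,w)$ by $(vt_a,wt_a)$.
We use the following result of Kato. In his conventions the order is
reversed and $B$ and $B^-$ are exchanged.

\begin{prop}[{\cite{Ka}, Theorem B and the dimension formula}]
\label{kato.prop}
The set $X(v,w)$ is nonempty if and only if $v\le w$. It is then an
irreducible normal projective variety of dimension $\ell(w)-\ell(v)$.
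Moreover $X(e,w_0t_\beta)=\Q_\beta(G/B)$.
\end{prop}

If $v\le wt_{-\alpha_i^\vee}$, let $\partial_i(v,w)$ be the image of
the finite map $\P^1\times X(v,wt_{-\alpha_i^\vee})\to X(v,w)$ that
multiplies $f_i$ by a nonzero polynomial of degree at most one. From
the definitions, the complement of $U(v,w)$ in $X(v,w)$ is the union of
the prime divisors
\begin{equation}\label{boundary.eqn}
 X(v',w)\ \ (v\lessdot v'\le w),\qquad
 X(v,w')\ \ (v\le w'\lessdot w),\qquad \partial_i(v,w).
\end{equation}
We call these the \emph{boundary divisors} of $X(v,w)$.

\begin{lemma}\label{interval.lem}
Suppose $x<y$ and $\ell(y)-\ell(x)=2$. Then either two elements lie
strictly between $x$ and $y$, or $y=xt_{\alpha_i^\vee}$ for some $i$.
\end{lemma}

\begin{proof}
Write $x=ut_a$ and $y=u't_b$, and take $\gamma$ deep in the dominant
chamber. The elements $\hat x=xt_\gamma$ and $\hat y=yt_\gamma$ are
maximal in $\hat xW$ and $\hat yW$, and the Bruhat interval between
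them has two middle elements. Let $m$ be one of these.

If $m$ is maximal in $mW$, then $m=u''t_{\gamma+c}$ with $\gamma+c$
dominant. Passing to double cosets of $W$ gives $a_j\le c_j\le b_j$ for
all $j$. Hence $u''t_c$ lies in a finite set independent of $\gamma$,
and so $x<u''t_c<y$. If this holds for both middle elements, we are
done.

Otherwise $ms_i$ is longer than $m$ for some $i\in I$, and the lifting
property gives $ms_i=\hat y$. Thus $\hat x^{-1}\hat ys_i$ is a
reflection. This means that $u^{-1}u's_i=s_\alpha$ for a root $\alpha$
and that
\[
 s_i(\gamma+b)-(\gamma+a)
 =b-a-\langle\gamma+b,\alpha_i\rangle\alpha_i^\vee
\]
is a multiple of $\alpha^\vee$. Since $\langle\gamma,\alpha_i\rangle$
is large, $\alpha=\pm\alpha_i$. Therefore $u=u'$ and
$b-a\in\Z\alpha_i^\vee$. Comparing lengths gives $b-a=\alpha_i^\vee$.
\end{proof}

\begin{lemma}\label{corner.lem}
Let $X'$ be a boundary divisor of $X(v,w)$ of one of the first two
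kinds in~\eqref{boundary.eqn}. Every boundary divisor of $X'$ lies in a
boundary divisor of $X(v,w)$ other than $X'$.
\end{lemma}

\begin{proof}
Let $X'=X(v,w')$; the other case is symmetric. We have
$X(v',w')\subseteq X(v',w)$ and
$\partial_i(v,w')\subseteq\partial_i(v,w)$. Now let $w''\lessdot w'$.
By Lemma~\ref{interval.lem}, either $w''\lessdot w_1\lessdot w$ with
$w_1\ne w'$, or $w''=wt_{-\alpha_i^\vee}$. So $X(v,w'')$ lies in
$X(v,w_1)$ or in $\partial_i(v,w)$.
\end{proof}

\subsection{Partial flag varieties}
The varieties $Y_d(u,u')$ are normal by the parabolic version of
Proposition~\ref{kato.prop}, also proved in~\cite{Ka}. Their coordinate
rings can be computed on $G/B$.

\begin{prop}\label{parabolic.prop}
For each Richardson subvariety $Y\subseteq\Q_d(G/P)$ there are $v\le w$
such that pullback gives
$H^0(Y,\cO(\lambda))=H^0(X(v,w),\cO(\lambda))$ for all
$\lambda\in\N^{I_P}$.
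\end{prop}

\begin{proof}
Woodward~\cite{Wo} shows that $d$ has a lift $\beta\in\N^I$ such that
$\M_\beta(G/B)\to\M_d(G/P)$ is dominant with irreducible general fibre.
Let $\M'\subseteq\M_d(G/P)$ be a $G$-stable dense open set over which
the fibres are nonempty and irreducible. A general
$G\times G$-translate of $X^u\times X_{u'}$ is a diagonal translate,
because $B^-B$ is open in $G$. By Kleiman's theorem~\cite{Kl},
$Y\cap\M'$ is therefore dense in $Y=Y_d(u,u')$.

Choose $u$ minimal and $u'$ maximal in their cosets modulo $W_P$. The
preimage of $Y\cap\M'$ in $\M_\beta(G/B)$ is then a nonempty open
subset of $X=X(u,u't_\beta)$. So the projection $\pi:X\to Y$ is
surjective with irreducible general fibre. As $Y$ is normal,
$\pi_*\cO_X=\cO_Y$.
\end{proof}

\section{Valuations and Khovanskii bases}\label{val.sec}

\subsection{Generalities}
Let $K=\C(\tau_1,\dots,\tau_n)$, and give $\Z^n$ a total order
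compatible with addition. For a nonzero Laurent polynomial $g$, let
$\nu(g)$ be the least exponent occurring in $g$, and put
$\nu(g/h)=\nu(g)-\nu(h)$.

\begin{defn}
A valuation of this form on the function field of a variety $U$ is a
\emph{chart valuation}. It is \emph{full} on $U$ if every element of
$\Z^n$ is the value of a regular function on $U$.
\end{defn}

On a finite-dimensional subspace $L\subseteq K$, the valuation takes
exactly $\dim L$ values. Consider a graded algebra
$A=\bigoplus_{\lambda\in\N^r}A_\lambda$ with finite-dimensional pieces
$A_\lambda\subseteq K$. Its initial terms span the algebra of the value
semigroup $\Gamma=\{(\lambda,\nu(g))\mid 0\ne g\in A_\lambda\}$.
Elements of $A$ whose values generate $\Gamma$ form a \emph{Khovanskii
basis}, the analogue for valuations of a \textsc{sagbi} basis. If
$\Gamma$ is finitely generated, there is a flat family of graded
algebras over the affine line with general fibre $A$ and special fibre
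$\C[\Gamma]$; see~\cite{An,Ca}.

We need a lemma of Thurston~\cite{Th}, stated by him for norms. We
include a proof.

\begin{lemma}\label{thurston.lem}
Let $H:\Z^r\to\Z$ satisfy $H(y+y')\le H(y)+H(y')$ and $H(my)=mH(y)$ for
$m\in\N$. Then $H$ is the maximum of finitely many integral linear
forms.
\end{lemma}

\begin{proof}
For $y,x\in\Z^r$, the integers $H(my+x)-mH(y)$ decrease weakly with $m$
and are at least $-H(-x)$. Let $H_y(x)$ be their eventual value. Then
$H_y$ satisfies the hypotheses of the lemma, $H_y\le H$, and
$H_y(\pm y)=\pm H(y)$. If $H(x)+H(-x)=0$, then $H_y(\pm x)=H(\pm x)$,
since $H_y(x)+H_y(-x)\ge0$.

Apply this operation for $y$ and then successively for the basis
vectors $e_1,\dots,e_r$. The resulting function $l$ is subadditive with
$l(-e_j)=-l(e_j)$ for all $j$, so it is linear. It satisfies $l\le H$
and $l(y)=H(y)$. Finally, only finitely many integral linear forms are
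bounded by $H$, because $-H(-e_j)\le l(e_j)\le H(e_j)$.
\end{proof}

\subsection{A criterion for finite generation}
Let $X$ be a normal projective variety of dimension $n\ge1$, and let
$U$ be the complement of prime divisors $D_1,\dots,D_r$. For
$a\in\Z^r$, write $L(a)=H^0(X,\cO(\sum a_jD_j))\subseteq\C(X)$.

\begin{defn}
A \emph{boundary form} for $(X,U)$ is a nonzero rational $n$-form that
vanishes along no prime divisor of $X$ and has a pole along each $D_j$.
\end{defn}

\begin{prop}\label{criterion.prop}
Suppose that $(X,U)$ has a boundary form $\omega$ and that $\nu$ is a
chart valuation which is full on $U$. Then all poles of $\omega$ are
simple, and
\[
 \Sigma:=\{(a,\nu(g))\mid a\in\Z^r,\ 0\ne g\in L(a)\}
\]
is the set of all lattice points of a rational polyhedral cone in
$\R^r\times\R^n$.
\end{prop}

Related finite generation results have been obtained from theta
functions~\cite{GHKK} and from the minimal model
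program~\cite{XZ,Liu}. Our proof uses the link between anticanonical
sections and Frobenius splittings found by Mehta and Ramanathan;
see~\cite[\S1.3]{BK}. Splittings are used to prove finite generation of
monoids in~\cite{DST}.

\begin{proof}
Let $\mathbf 1=(1,\dots,1)\in\Z^r$ and define
\[
 H(a,\mu):=\min\{m\in\Z\mid(a+m\mathbf1,\mu)\in\Sigma\}.
\]
The set on the right is nonempty by fullness. Fullness also gives
$r\ge1$, so $L(a+m\mathbf1)=0$ for $m\ll0$ and the minimum exists. The
function $H$ is subadditive, and $\Sigma=\{H\le0\}$. By
Lemma~\ref{thurston.lem}, it suffices to show that the poles of
$\omega$ are simple and that
\begin{equation}\label{homog.eqn}
 H(my)=mH(y)\qquad(m\in\N,\ y\in\Z^r\times\Z^n).
\end{equation}

\emph{Positive characteristic.}
Suppose first that the hypotheses hold over an algebraically closed
field of characteristic $p$. Let $\omega_0=\bigwedge d\tau_k/\tau_k$
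and put $\nu(g\omega_0)=\nu(g)$. The Cartier operator $C$ on rational
$n$-forms is additive, satisfies $C(h^p\eta)=hC(\eta)$, and preserves
regularity at smooth points. It sends $\tau^{p\mu}\omega_0$ to
$\tau^\mu\omega_0$ and kills the other monomial multiples of
$\omega_0$. Writing $\eta=gh^{-p}\omega_0$ with Laurent polynomials
$g,h$, we see that
\begin{equation}\label{cartier.eqn}
 \nu(\eta)=p\mu\quad\Longrightarrow\quad
 C\eta\ne0\ \text{ and }\ \nu(C\eta)=\mu .
\end{equation}

Let $E$ be a prime divisor of $X$. Factoring out $p$-th powers of a
uniformizer gives $\ord_EC\eta+1\ge(\ord_E\eta+1)/p$. Put
$\Phi(g)=C(g\omega)/\omega$ and $\epsilon_E=\ord_E\omega+1$. Then
\begin{equation}\label{pole.eqn}
 \ord_E\Phi(g)\ge\tfrac1p\ord_Eg-\bigl(1-\tfrac1p\bigr)\epsilon_E .
\end{equation}
Here $\epsilon_E\le1$ for all $E$, and $\epsilon_{D_j}\le0$. Hence
$\Phi$ preserves $\cO(U)$, and
$\ord_{D_j}\Phi(g)\ge\frac1p\ord_{D_j}g$.

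By fullness, choose $g\in\cO(U)$ with $\nu(g\omega)=0$.
By~\eqref{cartier.eqn}, $\nu(\Phi^k(g)\omega)=0$ for every $k$. For
large $k$ the function $\Phi^k(g)$ has no poles, so it is a nonzero
constant. Thus $\nu(\omega)=0$. Consequently $\nu(g)=p\mu$ implies
$\nu(\Phi(g))=\mu$ for any $g$. In particular $\Phi(1)$ is nonzero. It
has no poles, so it is constant, and \eqref{pole.eqn} gives
$\epsilon_E\ge0$ for all $E$. The poles of $\omega$ are therefore
simple.

If $g\in L(pa+m\mathbf1)$ has value $p\mu$, then $\Phi(g)$ lies in
$L(a+\lfloor m/p\rfloor\mathbf1)$ and has value $\mu$. So
$pH(y)\le H(py)$. For $m\le p^k$ we deduce
\[
 p^kH(y)\le H(p^ky)\le H(my)+(p^k-m)H(y).
\]
With subadditivity, this proves~\eqref{homog.eqn}.

\emph{Characteristic zero.}
Fix $m$ and $y$. Spread out $X$, the $D_j$, the $\tau_k$, the form
$\omega$ with its divisor, and $2n$ regular functions on $U$ with
values $\pm e_k$, over a finitely generated subring of $\C$. After
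localizing this ring, the geometric fibres over its closed points are
normal, satisfy the hypotheses, and have the same multiplicities in
$\dv\omega$. The numbers $H(y)$ and $H(my)$ are determined by the
values of $\nu$ on four of the spaces $L(a)$. Choose a basis with
distinct values in each of these. After a further localization, these
bases reduce to bases by generic base change, and their initial
coefficients remain nonzero. Thus $H(y)$ and $H(my)$ agree with their
counterparts in a fibre of positive characteristic. Both assertions
follow.
\end{proof}

To pass from a variety to a boundary divisor we use the standard
positivity of the different; compare~\cite[\S4.1]{Ko}.

\begin{lemma}\label{residue.lem}
Let $\omega$ be a rational top form on a normal complex variety $X$,
with $\dv\omega=-D$ for a reduced divisor $D$. Let $X'$ be a normal
component of $D$. The residue of $\omega$ on $X'$ vanishes along no
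prime divisor, and it has a pole along each prime divisor of $X'$ that
lies in another component of $D$.
\end{lemma}

\begin{proof}
Let $\eta$ be the generic point of a prime divisor of $X'$, and let $S$
be the minimal resolution of the two-dimensional scheme
$\Spec\cO_{X,\eta}$. On $S$ write $\dv\omega=-\tilde D-Z$, where
$\tilde D$ is the strict transform and $Z$ is exceptional. The strict
transform $\tilde X'$ is isomorphic to $\Spec\cO_{X',\eta}$ by
normality, and the residue has divisor
$-(\tilde D-\tilde X'+Z)|_{\tilde X'}$ on it. If $X$ is regular at
$\eta$, then $Z=0$ and the claims are clear.

Otherwise, each exceptional curve $E$ has $K_S\cdot E\ge0$. So
$Z\cdot E=-K_S\cdot E-\tilde D\cdot E\le0$, with strict inequality if
$E$ meets $\tilde X'$. The exceptional fibre is connected and negative
definite, so every exceptional curve has positive coefficient in $Z$.
The residue then has a pole at $\eta$.
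\end{proof}

\section{Richardson varieties and Gromov--Witten invariants}
\label{gw.sec}

Let $Y=Y_d(u,u')$ have dimension $m\ge1$, and suppose that
$\lambda_i>0$ for all $i\in I_P$. Let $h_\lambda$ be the hyperplane
class of the corresponding embedding of $G/P$. Denote by
$N_d(u,u';\lambda)$ the coefficient of $q^d[\mathrm{pt}]$ in the small
quantum product $[X^u]*[X_{u'}]*h_\lambda^{*m}$. For general points
$c_1,\dots,c_m\in\C^*$ and general hyperplane sections
$H_1,\dots,H_m$, this is the number of maps $f\in\M_d(G/P)$ with
\[
 f(0)\in X^u,\qquad f(\infty)\in X_{u'},\qquad
 f(c_j)\in H_j\quad(1\le j\le m);
\]
see~\cite[\S10]{FP}. As in the cases treated in~\cite{SS,Ru}, this
number is a degree.

\begin{prop}\label{degree.prop}
The degree of $Y$ with respect to $\cO(\lambda)$ is
$N_d(u,u';\lambda)$.
\end{prop}

\begin{proof}
The condition $f(c_j)\in H_j$ is the vanishing of a section of
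$\cO(\lambda)$. As $H_j$ varies, the common zeros of these sections are
the quasimaps with a base point at $c_j$. The set
$Y\setminus\M_d(G/P)$ has dimension less than $m$, and each quasimap
has finitely many base points. Since the $c_j$ are general, the
elements of this set having a base point at $c_j$ exactly for $j\in J$
form a locus of dimension less than $m-|J|$. The remaining $m-|J|$
general sections have no common zero on that locus. So all common zeros
of the $m$ sections lie in $\M_d(G/P)$, where they form a finite
reduced scheme by Bertini's theorem.
\end{proof}

\section{The toric degeneration}\label{toric.sec}

We now verify the two hypotheses of Proposition~\ref{criterion.prop}
for the pairs $(X(v,w),U(v,w))$.

\subsection{A term order for based maps}
For $\beta\in\N^I$, consider polynomials with indeterminate
coefficients
\[
 Q_i=z^{\beta_i}+\sum_{k<\beta_i}q_{ik}z^k,\qquad
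 R_i=\sum_{k<\beta_i}r_{ik}z^k .
\]
Write $\Res(Q,R)$ for the product of the values of $R$ at the roots of
$Q$. In the next lemma $I$ may be any finite set. The proof selects a
staircase vertex of the Newton polytope of the resultant;
compare~\cite{GKZ}.

\begin{lemma}\label{order.lem}
There is a chart valuation $\nu$ on $\C(q_{ik},r_{ik})$ with the
following property. Let $A$ be a subring containing all $q_{ik}$,
$r_{ik}$ and $Q_i(0)^{-1}$, and for each $i$ an element
\begin{equation}\label{F.eqn}
 F_i=\Res(Q_i,R_i)^{-1}\prod_{j\ne i}\Res(Q_i,Q_j)^{m_{ij}}
 \qquad(m_{ij}\in\Z).
\end{equation}
Then $\nu(A\setminus0)=\Z^{2|\beta|}$.
\end{lemma}

\begin{proof}
Discard the indices with $\beta_i=0$ and order the others. Real weights
on the variables, linearly independent over the rationals, define a
chart valuation and a corresponding nonarchimedean absolute value.
Extend the latter to an algebraic closure. Put $q_{i\beta_i}=1$. The
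ratios below are multiplicatively independent, so we may choose the
weights so that
\[
 \Bigl|\frac{q_{i0}}{q_{i1}}\Bigr|<\Bigl|\frac{r_{i0}}{r_{i1}}\Bigr|<
 \Bigl|\frac{q_{i1}}{q_{i2}}\Bigr|<\dots<
 \Bigl|\frac{r_{i,\beta_i-2}}{r_{i,\beta_i-1}}\Bigr|<
 \Bigl|\frac{q_{i,\beta_i-1}}{q_{i\beta_i}}\Bigr|,
\]
and so that the whole chain for $i$ lies below the chain for $j$ when
$i<j$.

By the Newton polygon, $Q_i$ has roots $\zeta_{ik}$, $0\le k<\beta_i$,
with $|\zeta_{ik}|=|q_{ik}/q_{i,k+1}|$. The unique largest term of
$R_i(\zeta_{ik})$ is $r_{ik}\zeta_{ik}^k$. For $i<j$, the unique
largest term of $Q_j(\zeta_{ik})$ is $q_{j0}$. Taking products over $k$
gives
\[
 \nu(\Res(Q_i,R_i))=
 \nu(q_{i1}\dotsm q_{i,\beta_i-1}\,r_{i0}\dotsm r_{i,\beta_i-1})
\]
and $\nu(\Res(Q_i,Q_j))=\nu(\Res(Q_j,Q_i))=\beta_i\nu(q_{j0})$ for
$i<j$. Each $q_{j0}$ is a unit of $A$. After multiplication by a unit,
$F_i$ therefore has the value of
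$(q_{i1}\dotsm q_{i,\beta_i-1}r_{i0}\dotsm r_{i,\beta_i-1})^{-1}$.
Multiplying by all but one of these variables gives an element with the
value of the inverse of the remaining one. So $\nu(A\setminus0)$
contains each basis vector and its negative.
\end{proof}

Let $Z_\beta=\{f\in\Q_\beta(G/B)\mid\pos_\infty f=t_\beta\}$ be the
\emph{zastava space}. It is open in $X(e,t_\beta)$, so it is normal and
irreducible of dimension $2|\beta|$. Let $Z_\beta^\circ$ be its open
subset of maps without base points. Normalize $f\in Z_\beta$ by
$f_i(\infty)=\xi_i$. Let $p_i$ and $p_i'$ be the coordinates on $V_i$
along the weight spaces $\varpi_i$ and $\varpi_i-\alpha_i$, with
$p_i(\xi_i)=1$. Then $Q_i=p_i(f_i)$ and $R_i=p_i'(f_i)$ have the shape
above, and their coefficients define a morphism
$\kappa:Z_\beta\to\C^{2|\beta|}$.

We recall from~\cite[Proposition 2, Corollary 1]{FKMM} that
$Z_\beta^\circ$ is symplectic. On a dense open set the roots
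$\zeta_{ik}$ of the $Q_i$ are all distinct, and together with
$y_{ik}=R_i(\zeta_{ik})$ they form \'etale coordinates. The top power
of the symplectic form is a nonzero constant multiple of
\begin{equation}\label{volume.eqn}
 \omega_Z:=\bigwedge_{i,k}d\zeta_{ik}\wedge\frac{dy_{ik}}{y_{ik}}
 =\pm\frac{\bigwedge_{i,k}dq_{ik}\wedge dr_{ik}}
          {\prod_i\Res(Q_i,R_i)} .
\end{equation}
In the last equality two Vandermonde determinants cancel.

\begin{prop}\label{base.prop}
The morphism $\kappa$ is birational, and the valuation of
Lemma~\ref{order.lem} is full on $U(e,t_\beta)$.
\end{prop}

\begin{proof}
The first statement is known, and we recall the argument. Let
$f\in Z_\beta^\circ$ have distinct $\zeta_{ik}$. Write $f(z)=n(z)B$
with $n(z)\in N^-(\C(z))$. Then $n(\infty)=1$, and $n$ is regular away
from the $\zeta_{ik}$. The open subset of $G/B$ where $p_j\ne0$ for all
$j\ne i$ is the product of a unipotent group and a projective line with
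coordinate $p_i'/p_i$. So $n(z)=n'(z)n_i(R_i/Q_i)$, where $n_i$
parametrizes the root subgroup of $-\alpha_i$ and $n'$ is regular at
the roots of $Q_i$. If another such map $\tilde f$ has the same image
under $\kappa$, then $\tilde nn^{-1}$ is regular on all of $\P^1$ and
so equals $1$. Thus $\kappa$ is generically injective, and it is
birational by dimension.

The set $U=U(e,t_\beta)$ is the locus in $Z_\beta^\circ$ where all
$Q_i(0)$ are nonzero. It remains to find the functions~\eqref{F.eqn}.
Put $m_{ij}=-\langle\alpha_j^\vee,\alpha_i\rangle$. Generalized minors
on $G$ satisfy~\cite[Theorem 1.17]{FZ}
\[
 \Delta_{\varpi_i,\varpi_i}\Delta_{s_i\varpi_i,s_i\varpi_i}
 -\Delta_{s_i\varpi_i,\varpi_i}\Delta_{\varpi_i,s_i\varpi_i}
 =\prod_{j\ne i}\Delta_{\varpi_j,\varpi_j}^{m_{ij}} .
\]
On $G/N\subseteq\bigoplus V_j$ we have $p_i=\Delta_{\varpi_i,\varpi_i}$
and, after scaling, $p_i'=\Delta_{s_i\varpi_i,\varpi_i}$. Right
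translation by $N$ changes $\Delta_{\varpi_i,s_i\varpi_i}$ by multiples
of $p_i$. This minor therefore descends to a regular function $p_i''$
on the subscheme $\{p_i=0\}$ of $G/N$, and there
$p_i'p_i''=-\prod_{j\ne i}p_j^{m_{ij}}$.

Evaluation $U\times\C\to G/N$ sends the subscheme $\{Q_i=0\}$ into
$\{p_i=0\}$. The former is finite and flat over $U$, so we may take
norms of the last identity. The norm of $p_i''$ is $\pm F_i$, which is
therefore regular on $U$.
\end{proof}

\begin{ex}
Let $G=\mathrm{SL}_3$ and $\beta=(1,1)$, so that $Q_i=z+q_i$ and
$R_i=r_i$. Then $Z_\beta$ is the hypersurface $b(q_2-q_1)=r_1r_2$ in
$\C^5$. The coordinate $b$ is not a Laurent polynomial in the chart,
and its initial term is $r_1r_2/q_2$. The valuation degenerates
$Z_\beta$ to the toric hypersurface $bq_2=r_1r_2$.
\end{ex}

\subsection{Full valuations on all Richardson varieties}
We reduce to Proposition~\ref{base.prop} by a semi-infinite form of
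Deodhar's recursion~\cite{De}. Consider the Iwahori subgroups
\[
 \mathbf I^-=\{g\in G[[z]]\mid g(0)\in B^-\},\qquad
 \mathbf I^+=\{g\in G[[z^{-1}]]\mid g(\infty)\in B\}.
\]
For $x=ut_a$, let $e_x=(z^{a_i}\dot u\xi_i)_i\in\Q$. Since points of
$G/N$ over a power series ring lift to $G$, we have $\pos_0f=x$ exactly
when $f\in\mathbf I^-e_x$, and $\pos_\infty f=x$ exactly when
$f\in\mathbf I^+e_x$.

Let $s$ be a simple reflection of $\Waf$, possibly the affine one. Then
$\ell(sx)=\ell(x)\pm1$ according as $sx>x$ or $sx<x$, and the sign
depends only on the finite part of $x$. Let
$S\cong\mathrm{SL}_2$ be the corresponding subgroup of $G[z,z^{-1}]$.
It acts on $\Q$ and preserves the absence of base points in $\C^*$. Let
$S$ act on $\P^1$ so that its root subgroup in $\mathbf I^+$ fixes $0$,
and its root subgroup $\{n(c)\}$ in $\mathbf I^-$ acts by
$\zeta\mapsto\zeta+c$.

\begin{lemma}\label{two.lem}
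Suppose that $x<sx$ and $sy<y$. The union $V$ of the four sets
$U(x',y')$, with $x'\in\{x,sx\}$ and $y'\in\{y,sy\}$, is $S$-stable.
There are equivariant morphisms $\psi_0,\psi_\infty:V\to\P^1$ such that
\[
 \pos_0f=sx\iff\psi_0(f)=\infty,\qquad
 \pos_\infty f=sy\iff\psi_\infty(f)=0 .
\]
\end{lemma}

\begin{proof}
As $x<sx$, the orbit $Se_x$ is a projective line, with $e_x$ at $0$ and
$e_{sx}$ at $\infty$. So $\mathbf I^-e_x\cup\mathbf I^-e_{sx}$ is the
orbit of $e_x$ under the minimal parahoric subgroup $\mathbf I^-S$. Its
points have the form $ghe_x$, with $h\in S$ and $g$ in the
pro-unipotent radical.

Write $f^\otimes=\bigotimes_if_i(z)$. The vector $e_x^\otimes$ is a
highest weight vector of a nontrivial irreducible $S$-module $L$.
Choose a projection $\mathrm{pr}$ of $(\bigotimes V_i)((z))$ onto $L$
that commutes with $S$, $T$ and rotation of $z$, and involves finitely
many powers of $z$. No nonempty sum of roots of the radical is a
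multiple of the root of $S$. Hence
$\mathrm{pr}((ghe_x)^\otimes)=he_x^\otimes$. Thus
$f\mapsto[\mathrm{pr}(f^\otimes)]$ is an equivariant morphism to the
rational normal curve in $\P(L)$, and this is $\psi_0$. The same
construction with $\mathbf I^+$ and $e_{sy}$ gives $\psi_\infty$.
\end{proof}

\begin{prop}\label{full.prop}
For all $v\le w$, there is a chart valuation which is full on $U(v,w)$.
\end{prop}

\begin{proof}
We use induction on the dimension. Let $s$ be a simple reflection with
$sw<w$. There are two cases.

(a) Suppose that $sv<v$. Apply Lemma~\ref{two.lem} with
$(x,y)=(sv,w)$. Then
\[
 U(v,w)=\{\psi_0=\infty,\ \psi_\infty\ne0\},\qquad
 U(sv,sw)=\{\psi_0\ne\infty,\ \psi_\infty=0\}.
\]
A representative of $s$ carries the first set onto
$\{\psi_0=0,\ \psi_\infty\ne\infty\}$. The map
$f\mapsto n(-\psi_\infty(f))f$ carries this onto the second set, with
inverse $f\mapsto n(-\psi_0(f))f$. So $U(v,w)\cong U(sv,sw)$.

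(b) Suppose that $sv>v$. Take $(x,y)=(v,w)$, so that
$U(v,w)=\{\psi_0\ne\infty,\ \psi_\infty\ne0\}$. The functions $\psi_0$
and $\tau=1/\psi_\infty$ are regular on this set. The locus
$\tau\ne0$ is nonempty because $V$ is $S$-stable, and
$(\tau,f')\mapsto n(\tau^{-1})f'$ identifies it with
$\C^*\times U(v,sw)$. By induction there is a full valuation $\nu'$ on
$U(v,sw)$. Adjoin $\tau$ to its chart, and order exponents first by the
power of $\tau$. The resulting valuation has $\nu(\tau)=(1,0)$. Since
$\psi_0=\tau^{-1}+\psi_0(f')$, it has $\nu(\psi_0)=(-1,0)$. If $g$ is
regular on $U(v,sw)$, then $\tau^kg$ is regular on $U(v,w)$ for large
$k$ and has value $(k,\nu'(g))$. So $\nu$ is full.

In both cases $w$ is replaced by $sw<w$. By such steps $w$ can be
brought to have any prescribed finite part $u$. Indeed, let
$w'=ut_{-\gamma}$ with $\gamma$ deep in the dominant chamber. The
Coxeter length of $ww'^{-1}$ is $\ell(w)-\ell(w')$, so a reduced word
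for this element gives a descending sequence from $w$ to $w'$.

Follow such a sequence for $u=w_0$. We are done if case (b) occurs, so
we may assume by (a) that $w$ has finite part $w_0$. Then $s_iw<w$ for
every $i\in I$. Case (b) applies to some $s_i$ unless $v$ also has
finite part $w_0$. In that event follow a sequence for $u=e$. The two
finite parts remain equal, so only case (a) occurs. We arrive at
$U(t_a,t_b)\cong U(e,t_{b-a})$, and Proposition~\ref{base.prop}
applies.
\end{proof}

\subsection{Boundary forms}

\begin{prop}\label{form.prop}
For all $v<w$, the pair $(X(v,w),U(v,w))$ has a boundary form.
\end{prop}

\begin{proof}
We begin with $X(e,w_0t_\beta)=\Q_\beta(G/B)$, following the
computation of the canonical class in~\cite{BF}. The form $\omega_Z$
of~\eqref{volume.eqn} is regular and nowhere zero on $Z_\beta^\circ$.
The complement of $Z_\beta^\circ$ in $Z_\beta$ has one component for
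each $i$ with $\beta_i>0$. Its points are obtained from those of
$Z_{\beta-\alpha_i^\vee}$ by multiplying $f_i$ by some $z-c$. By
Proposition~\ref{base.prop} for $\beta-\alpha_i^\vee$, this component
dominates the hypersurface $\Res(Q_i,R_i)=0$. The birational morphism
$\kappa$ is therefore an isomorphism at its generic point, and
$\omega_Z$ has a pole there.

The group $B$ acts on $Z_\beta$, and $b^*\omega_Z/\omega_Z$ is a unit
on $B\times Z_\beta^\circ$ which equals $1$ for $b=1$. By Rosenlicht's
theorem on units of a product, it is a character of $B$. The torus $T$
fixes the $\zeta_{ik}$ and scales the $y_{ik}$, so this character is
trivial.

The quasimaps with no base point at $\infty$ form an open set
$G\times_BZ_\beta$, whose complement in $\Q_\beta(G/B)$ has codimension
at least two. By $B$-invariance, $\omega_Z$ defines a relative top form
for the evaluation $\mathrm{ev}_\infty:G\times_BZ_\beta\to G/B$. Its
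divisor is $-D$, where $D$ is effective with support
$\bigcup_i\partial_i(e,w_0t_\beta)$. Let $p_i^-$ be the lowest weight
coordinate on $V_i$, and consider the sections
\[
 \sigma_0=\prod_ip_i(f_i(0)),\qquad
 \sigma_\infty=\prod_ip_i^-(f_i(\infty))
\]
of $\cO(\sum\varpi_i)$. There is a rational top form $\eta$ on $G/B$
with divisor $-2\sum\dv p_i^-$. Then
$(\sigma_\infty/\sigma_0)\,\mathrm{ev}_\infty^*\eta\wedge\omega_Z$ has
divisor $-D-\dv\sigma_0-\dv\sigma_\infty$. This divisor has support the
complement of $U(e,w_0t_\beta)$, so we have a boundary form.

For general $v<w$ we may translate so that
$e\le v<w\le w_0t_\beta$. There is then a chain
\[
 \Q_\beta(G/B)=X_0\supset X_1\supset\dots\supset X_k=X(v,w)
\]
in which each $X_{j+1}$ is a boundary divisor of $X_j$ of one of the
first two kinds. Suppose that $X_j$ has a boundary form. Its poles are
simple by Propositions~\ref{full.prop} and~\ref{criterion.prop}. By
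Lemmas~\ref{residue.lem} and~\ref{corner.lem}, its residue on the
normal variety $X_{j+1}$ is again a boundary form.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Choose $X=X(v,w)$ as in Proposition~\ref{parabolic.prop}. We may assume
that $n=\dim X\ge1$. By Propositions~\ref{full.prop}
and~\ref{form.prop}, Proposition~\ref{criterion.prop} applies to
$(X,U(v,w))$. Let $\Sigma$ be the resulting semigroup.

Write $v=ut_b$. The coefficient of $z^{b_i}\dot u\xi_i$ in $f_i$ is a
section of $\cO(\varpi_i)$ with no zero on $U(v,w)$. Dividing by
monomials in these sections identifies $H^0(X,\cO(\lambda))$ with
$L(a(\lambda))$, compatibly with products, where $a(\lambda)$ is linear
in $\lambda$. The value semigroup of $\C[Y]$ is therefore
\[
 \Gamma=\{(\lambda,\mu)\in\N^{I_P}\times\Z^n\mid
 (a(\lambda),\mu)\in\Sigma\}.
\]
This is the set of lattice points of a rational polyhedral cone. It is
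finitely generated by Gordan's lemma, so $\C[Y]$ degenerates to
$\C[\Gamma]$. Restricting to the multiples of one $\lambda$ gives the
last assertion.
\end{proof}

Let $\Delta_\lambda$ be the slice of this cone at $\lambda$. It is a
rational polytope containing $0$; it is bounded because its lattice
points are finite in number.

\begin{cor}\label{main.cor}
Let $Y=Y_d(u,u')$ have dimension $m\ge1$, and let $\lambda_i>0$ for all
$i\in I_P$.
\begin{enumerate}
\item The rings $\C[Y]$ and $\bigoplus_kH^0(Y,\cO(k\lambda))$, and the
variety $Y$, are Cohen--Macaulay and have rational singularities.
\item The dimension of $H^0(Y,\cO(k\lambda))$ is the number of lattice
points in $k\Delta_\lambda$.
\item We have $N_d(u,u';\lambda)=m!\operatorname{vol}(\Delta_\lambda)$,
where volume is measured by the lattice in the span of
$\Delta_\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
Normal affine semigroup rings are Cohen--Macaulay~\cite{Ho} and have
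rational singularities. Both properties pass from the special fibre of
a flat graded family to the general fibre~\cite{El}, and from a section
ring to its $\Proj$. The second statement counts the values of $\nu$.
The third follows from it and Proposition~\ref{degree.prop} by
comparing leading terms in $k$.
\end{proof}

\subsection{Coulomb branches}
Lemma~\ref{order.lem} places no restriction on the integers $m_{ij}$,
so the method is not limited to Dynkin diagrams. Take a finite quiver
without loops, with vertex set $I$, dimension vector $\beta\ne0$ and
framing vector $(l_i)$. Let $A$ be the coordinate ring of its Coulomb
branch, as defined by Braverman, Finkelberg and Nakajima~\cite{BFN}.
Assume that the monopole grading of $A$ is nonnegative with $A_0=\C$;
such a theory is called \emph{good or ugly}. The Hilbert series of $A$
is then given by the monopole formula.

\begin{thm}\label{coulomb.thm}
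The graded ring $A$ degenerates flatly to a normal affine semigroup
ring. Hence the monopole formula enumerates the lattice points of a
rational polyhedral cone, graded by a linear form.
\end{thm}

\begin{proof}
We use the following facts from~\cite[\S\S5--6]{BFN} and
\cite[Appendix A]{BFN2}. The ring $A$ is a finitely generated normal
domain. The smooth locus of $\Spec A$ carries a symplectic form
$\Omega$ of degree $2$. The fraction field of $A$ is the subfield of
$\C(\zeta_{ik},\mathsf u_{ik})$ invariant under $\prod_iS_{\beta_i}$,
where $0\le k<\beta_i$ and $\deg\zeta_{ik}=2$. Put
$Q_i=\prod_k(z-\zeta_{ik})$, and let $R_i$ be the polynomial of degree
less than $\beta_i$ with
$R_i(\zeta_{ik})=\mathsf u_{ik}\prod_{i\to j}Q_j(\zeta_{ik})$. The
formulas for minuscule monopole operators show that the coefficients of
$Q_i$ and $R_i$ are homogeneous elements of $A$, and that $A$ contains
\[
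 \prod_k\Bigl(\mathsf u_{ik}^{-1}\zeta_{ik}^{l_i}
 \prod_{j\to i}Q_j(\zeta_{ik})\Bigr)=\pm Q_i(0)^{l_i}F_i .
\]
Here $F_i$ is as in~\eqref{F.eqn}, with $m_{ij}$ the number of edges
joining $i$ and $j$. The coefficients of the $Q_i$ and $R_i$ generate
the fraction field. Lemma~\ref{order.lem} thus gives a valuation $\nu$
which is full on $U=\{\prod Q_i(0)\ne0\}\subseteq\Spec A$.

Let $X=\Proj A[h]$ with $\deg h=1$. This normal projective variety is
the union of $\Spec A$ and a prime divisor $D_\infty$. The form
$\omega=\Omega^{|\beta|}/\prod Q_i(0)$ has degree zero. It can
therefore be written $dg/g\wedge\omega'$, where $g$ is a homogeneous
rational function of least positive degree and $\omega'$ is a rational
top form on $\Proj A$. Since $1/g$ is a uniformizer at $D_\infty$, the
form has a pole there. So $\omega$ is a boundary form for $(X,U)$.

By Proposition~\ref{criterion.prop}, the pairs $(k,\nu(f))$ with
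$0\ne f\in H^0(X,\cO(kD_\infty))$ are the lattice points of a rational
polyhedral cone. This cone is stable under increasing $k$. Its
projection is therefore a rational polyhedral cone whose set of lattice
points is exactly $\nu(A\setminus0)$. As the chart coordinates are
homogeneous, the degree of a homogeneous element is a linear function
of its value.
\end{proof}

For the Grassmannian, the degeneration of~\cite{SS} has two further
features: its polytope is given by explicit inequalities, and its
semigroup is generated in degree one. Our argument supplies neither,
and so it does not recover the quadratic Gr\"obner bases
of~\cite{SS,Ru}. It would be interesting to determine the facets of
$\Delta_\lambda$, and to know for which $G/P$ the valuation can be
chosen so that sections of degree one form a Khovanskii basis.

\end{document}
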